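# Extreme values of the argument of the zeta function without the Riemann hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that $S(t)=\Omega_\pm\big(\sqrt{\log t/\log\log t}\big)$. The exponent $1/2$ of $\log t$ is conjecturally optimal, and the best unconditional exponent had been $1/3$ since Selberg's work of 1946. The main tool is a form of Selberg's zero-density theorem in which the zeros are weighted, with no loss, by the square of an arbitrary Dirichlet polynomial of length $T^\theta$, $\theta<1/2$.

## 1. Introduction

### Previous results

How large can $\log L$ be on the critical line? Following Soundararajan, Chandee [4, Theorem 2.1] showed on GRH that $\log|L(\frac12)|$ is at most a sum over prime powers up to $x$, plus $O(\log C/\log x)$, where $C$ is the conductor. Write
$$S(t)=\frac1\pi\operatorname{Im}\log\zeta(\tfrac12+it),\qquad S_1(t)=\int_0^tS(u)\,du .$$
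Refinements of that approach [5, 3] give, on RH,
$$\log|\zeta(\tfrac12+it)|\le\Big(\frac{\log2}{2}+o(1)\Big)\frac{\log t}{\log\log t},\qquad |S(t)|\le\Big(\frac14+o(1)\Big)\frac{\log t}{\log\log t}.$$
Farmer, Gonek and Hughes [8] conjecture that both quantities have maximal order $\sqrt{\log t\log\log t}$.

For $\log|\zeta|$, values of size $(\log t)^{1/2+o(1)}$ are known unconditionally [15, 1]. For the argument, zeros off the critical line have been an obstacle.

- On RH, Montgomery [12] proved $S(t)=\Omega_\pm(\sqrt{\log t/\log\log t})$. Bondarenko–Seip [2] and Chirre–Mahatab [6] gained a factor $\sqrt{\log\log\log t}$, also on RH.
- Unconditionally, Selberg [14] proved $S(t)=\Omega_\pm((\log t)^{1/3}(\log\log t)^{-7/3})$. The best bound I know is Tsang's [18], namely $S(t)=\Omega_\pm((\log t/\log\log t)^{1/3})$. Dobner [7] explains why the existing method stops there.

### New results

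All the results below are unconditional.

**Theorem 1.** For each choice of sign, as $T\to\infty$,
$$\sup_{T\le t\le2T}\pm S(t)\ge\Big(\frac1{\pi\sqrt2}-o(1)\Big)\sqrt{\frac{\log T}{\log\log T}}.$$

This follows from the next theorem on taking $m=1$, $\chi_1=1$ and $z_1$ purely imaginary.

**Theorem 2.** Fix distinct primitive Dirichlet characters $\chi_1,\dots,\chi_m$ and $0<c<1/\sqrt2$. There is a constant $A$ with the following property. Let $T$ be large, and let $z\in\mathbb C^m$ have Euclidean norm $|z|\le c\sqrt{\log T/\log\log T}$. Then
$$\big|\log L(\tfrac12+it,\chi_j)-z_j\big|\le A\sqrt{\log\log T}\qquad(1\le j\le m)$$
for a set of $t\in[T,2T]$ of measure $\gg Te^{-3|z|^2}$.

Simultaneous large *moduli* were obtained by Heap–Li [10] and Sourmelidis [16]. Theorem 2 controls the moduli and the arguments together.

**Theorem 3.**

(a) For each $c<1/\sqrt{2\pi}$ there is $A$ such that, for large $T$ and $A/\log T\le h\le1/(A\log\log T)$,
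$$\sup_{T\le t\le2T}\pm\big(S(t+h)-S(t)\big)\ge c\sqrt{h\log T}.$$

(b) Let $\gamma_1\le\gamma_2\le\cdots$ be the positive ordinates of the zeros of $\zeta$. For each $c<1$ and all large $k$,
$$\limsup_{n\to\infty}\frac{\gamma_{n+k}-\gamma_n}{2\pi k/\log\gamma_n}\ge1+\frac c{\sqrt k},\qquad \liminf_{n\to\infty}\frac{\gamma_{n+k}-\gamma_n}{2\pi k/\log\gamma_n}\le1-\frac c{\sqrt k}.$$

(c) For large $T$, we have $\sup_{T\le t\le2T}\pm S_1(t)\gg(\log T)^{1/2}(\log\log T)^{-3/2}$.

The previous unconditional bounds, due to Selberg and Tsang, had $(h\log T)^{1/3}$ in (a) and $k^{-2/3}$ in (b); see [18, 11, 19]. On RH, Inoue, Kobayashi and Toma [11] obtain (a) and (b) with constants larger by a factor $\sqrt2$. In (c) the minus sign is the new case; there [18] gives $(\log T)^{1/3}(\log\log T)^{-4/3}$.

These results rest on two general theorems. Fix $0<\theta<\frac12$ and put $\kappa=(1-2\theta)/96$. A *resonator* is any Dirichlet polynomial
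$$R(t)=\sum_{n\le T^\theta}r(n)n^{-it}$$
with complex coefficients. We write $\|R\|^2=\sum_{n\le T^\theta}|r(n)|^2$. Fix a primitive character $\chi$, possibly trivial. Let $\rho=\beta+i\gamma$ run over the nontrivial zeros of $L(s)=L(s,\chi)$, with multiplicity.

**Theorem 4 (weighted zero density).** Uniformly for all resonators $R$ and all $\delta\ge0$,
$$\sum_{\substack{T/2\le\gamma\le3T\\|\beta-1/2|\ge\delta}}|R(\gamma)|^2\ll T^{1-4\kappa\delta}(\log T)\,\|R\|^2.$$

For $R=1$ this is Selberg's density theorem, up to the constant in the exponent. In §2 we fix a cutoff $g$ with $0\le g\le1$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$P_x(s,\chi)=\sum_{n\ge2}\frac{\Lambda(n)\chi(n)}{n^s\log n}\,g\Big(\frac{\log n}{\log x}\Big).$$

**Theorem 5.** Uniformly for all resonators $R$, all $2\le x\le T^\kappa$ and all $\sigma\ge\frac12$,
$$\int_T^{2T+1}\big|\log L(\sigma+it)-P_x(\sigma+it,\chi)\big|\,|R(t)|^2dt\ll x^{1/2-\sigma}\,\frac{\log T}{\log x}\,T\|R\|^2.$$

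So for Dirichlet $L$-functions, an estimate of Chandee's shape holds without GRH when averaged against any resonator. It is two-sided and includes the argument.

### The idea

The prime sum takes its extreme values on a very sparse set. Earlier proofs compare the measure of that set with the measure of the set of $t$ affected by zeros off the line. This comparison is what produces the exponent $1/3$ [7, §2]. We instead detect zeros directly in the measure $|R(t)|^2dt$.

The key estimate is Lemma 7. It shows that a resonator can amplify a ratio $L(s+w/\log T)/L(s)$ in mean square by at most $\exp(O(1+|w|^{1/2}))$. A compactly supported cutoff can have a transform that decays like $\exp(-c|w|^{2/3})$, which beats this growth. A mollifier built from such a cutoff therefore works for every resonator at once.

The method does not give the extra factor $\sqrt{\log\log\log t}$ known on RH, which comes from much longer resonators.

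## 2. Notation and standard facts

Throughout, $T$ is large and
$$\mathcal L=\log T,\qquad\varepsilon=12\kappa,\qquad\ell=\varepsilon\mathcal L,\qquad\text{so that}\qquad \tfrac12+4\varepsilon+\theta=1.$$
In §§2–6, constants depend only on $\theta$ and $\chi$. We define $\log L(\sigma+it)=-\int_\sigma^\infty\frac{L'}L(u+it)\,du$, ignoring the countably many $t$ that are ordinates of zeros.

For a formal series $F=\sum f(n)n^{-it}$, put $\|F\|^2=\sum|f(n)|^2$. Formal series are multiplied by Dirichlet convolution. If $F$ is supported on $n\le X$, the mean value theorem [13] states that for any interval $I$,
$$\int_I|F(t)|^2dt=(|I|+O(X))\|F\|^2.\tag{1}$$
A translate $R(t+u)$ of a resonator is a resonator with the same norm.

**The cutoff.** We use the classical infinite convolution construction. Let $d_j=j^{-3/2}/\zeta(3/2)$, let $U_j$ be independent and uniform on $[0,1]$, and put $V=1+\sum_{j\ge1}d_jU_j\in[1,2]$. Define
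$$g(v)=\mathbb P(V>v),\qquad\Phi(z)=\mathbb Ee^{zV}=e^z\prod_{j\ge1}\frac{e^{d_jz}-1}{d_jz}.$$
Write $u=\operatorname{Re}z$ and $u^+=\max(u,0)$. The $j$th factor has modulus at most $e^{d_ju^+}\min(1,2/(d_j|z|))$. For large $|z|$, there are $\gg|z|^{2/3}$ indices with $d_j|z|\ge2e$. Hence, for an absolute $c_0>0$,
$$|\Phi(z)|\ll e^{u+u^+}e^{-c_0|z|^{2/3}}.\tag{2}$$
We have $\Phi(0)=1$, and $\Phi(z)/z=\int g(v)e^{zv}dv$ for $u>0$. Inversion gives
$$\frac1{2\pi i}\int_{(a)}\Phi(z)e^{-zv}\frac{dz}z=\begin{cases}g(v),&a>0,\\g(v)-1,&a<0.\end{cases}\tag{3}$$

**The explicit formula.** Let $J=[T/3,7T/2]$. Suppose that $s=\sigma+it$ is not a zero, that $\sigma\ge\frac12$ and $t\in J$, and that $\log2\le\xi\le\ell$. Then
$$-\frac{L'}L(s)=\sum_n\frac{\Lambda(n)\chi(n)}{n^s}g\Big(\frac{\log n}\xi\Big)+\sum_{|\gamma-t|<T/3}\frac{\Phi(\xi(\rho-s))}{\rho-s}+O\big(e^{-\xi(\sigma-1/2)}\big).\tag{4}$$
To see this, use (3) to write the sum over $n$ as $\frac1{2\pi i}\int_{(2)}-\frac{L'}L(s+w)\Phi(\xi w)\frac{dw}w$, and move the contour to the left. By (2), each zero or pole $\omega$ with $|\operatorname{Im}\omega-t|\ge T/3$ contributes
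$$\ll Te^{-\xi(\sigma-1/2)}\exp\big(-c_0(\xi|\omega-s|)^{2/3}\big).$$
These points include the trivial zeros and the pole, and their total is within the error term.

Finally, the zeros are symmetric under $\rho\mapsto1-\bar\rho$, and the Hadamard product gives
$$\sum_\rho\operatorname{Re}\frac1{s-\rho}=\operatorname{Re}\frac{L'}L(s)+O(\mathcal L)\qquad(\tfrac12\le\sigma\le2,\ t\in J).\tag{5}$$

## 3. How much a resonator can amplify a ratio

For $\eta>0$ put $\varphi_\eta(a)=\prod_{p\mid a}(1-p^{-\eta})$. Note that
$$\frac1{\varphi_\eta(p^k)}\le1+\frac1{\eta\log p}.\tag{6}$$
The next lemma is a weighted Cauchy–Schwarz inequality, similar to the one used for the upper bound in [15, Theorem 2.1].

**Lemma 6.** For formal series $F=\sum f(a)a^{-it}$ and $H=\sum h(b)b^{-it}$,
$$\|FH\|^2\le\Big(\sum_a\frac{|f(a)|^2}{\varphi_\eta(a)}\Big)\Big(\sum_b|h(b)|^2b^\eta\Big).$$

*Proof.* We have $\sum_{ab=n}\varphi_\eta(a)b^{-\eta}=1$ for all $n$, as one checks on prime powers. By Cauchy–Schwarz,
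$$\Big|\sum_{ab=n}f(a)h(b)\Big|^2\le\sum_{ab=n}\frac{|f(a)|^2}{\varphi_\eta(a)}|h(b)|^2b^\eta .$$
Now sum over $n$. ∎

Let $Z_w$ be the formal series $\sum_n\chi(n)n^{-1/2-w/\ell}n^{-it}$.

**Lemma 7.** There is a constant $C>0$ such that, for $\operatorname{Re}w\ge1$, $\operatorname{Re}z\ge1$ and every resonator $R$,
$$\|Z_wZ_z^{-1}R\|\ll e^{C\sqrt{|w-z|}}\,\|R\|.$$

*Proof.* Put $v=1+|w-z|$ and $u_p=(\log p)/\ell$. The coefficients $f(a)$ of $Z_wZ_z^{-1}$ are multiplicative. For $k\ge1$,
$$|f(p^k)|\le p^{-k/2}\big|e^{-wu_p}-e^{-zu_p}\big|\le2p^{-k/2}e^{-u_p}\min(1,vu_p).$$
Choose $\eta=\sqrt v/\ell$. By (6),
$$\log\sum_a\frac{|f(a)|^2}{\varphi_\eta(a)}\ll\sum_p\frac{e^{-2u_p}}p\min(1,vu_p)^2\Big(1+\frac1{u_p\sqrt v}\Big).$$
Uniformly in $U>0$, we have $\sum_{U<u_p\le2U}1/p\ll1$. Summing over $U=2^j$ with $j\in\mathbb Z$, the right side is
$$\ll\sum_{U\le1/v}\big(v^2U^2+v^{3/2}U\big)+\sum_{U>1/v}e^{-2U}\Big(1+\frac1{U\sqrt v}\Big)\ll\sqrt v .$$
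Also $b^\eta\le e^{\theta\sqrt v/\varepsilon}$ for $b\le T^\theta$. The result follows from Lemma 6. ∎

## 4. One mollifier for all resonators

Define
$$M(s)=\sum_n\frac{\mu(n)\chi(n)}{n^s}g\Big(\frac{\log n}\ell\Big),\qquad D(s)=\sum_n\frac{\chi(n)}{n^s}g\Big(\frac{\log n-\mathcal L/2}\ell\Big).$$
Their lengths are at most $T^{2\varepsilon}$ and $T^{1/2+2\varepsilon}$. So $DMR$ has length at most $T$.

**Proposition 8.** There is a constant $\lambda_0\ge2$ such that, for $\lambda_0\le\lambda\le\ell$ and every resonator $R$,
$$\int_{T/4}^{4T}\Big|(LM)\Big(\frac12+\frac\lambda\ell+it\Big)-1\Big|^2|R(t)|^2dt\ll e^{-\lambda}T\|R\|^2.$$

*Proof.* Normalize $\|R\|=1$ and write $s=\frac12+\lambda/\ell+it$. The constants below are uniform for $2\le\lambda\le\ell$.

*Step 1: the Dirichlet polynomials.* Put $\Psi(w)=e^{w/(2\varepsilon)}\Phi(w)$. By (3), for real $v$ and $a\ne0$, we have coefficient by coefficient
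$$M(s)=\mathbf 1_{a<0}\,Z_\lambda^{-1}+\frac1{2\pi i}\int_{(a)}\Phi(z)Z_{\lambda+z}^{-1}\frac{dz}z,$$
$$D(s+iv/\ell)=\mathbf 1_{a<0}\,Z_{\lambda+iv}+\frac1{2\pi i}\int_{(a)}\Psi(w)Z_{\lambda+iv+w}\frac{dw}w.$$
We multiply these together and by $R$, and apply Minkowski's inequality and Lemma 7. In doing so we use
$$\sqrt{|iv+w-z|}\le\sqrt{|v|}+\sqrt{|w|}+\sqrt{|z|}$$
and the fact that $\int_{(a)}e^{C\sqrt{|z|}-c_0|z|^{2/3}}|dz|\ll1$ uniformly in $a$.

Taking $a=1$ gives
$$\|D(s+iv/\ell)M(s)R\|\ll e^{C\sqrt{|v|}}.\tag{7}$$
Next take $v=0$ and $a=-\lambda/2$. All subscripts have real part at least $\lambda/2\ge1$, so Lemma 7 applies. The product of the two leading terms is $1$. Each of the other three terms contains an integral, which supplies a factor $e^{-\lambda/2}$ by (2). Hence
$$\|(D(s)M(s)-1)R\|\ll e^{-\lambda/2}.\tag{8}$$

*Step 2: comparing $L$ with $D$.* Let $T/8\le t\le8T$. By (3),
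$$D(s)=\frac1{2\pi i}\int_{(\ell)}\Psi(w)L(s+w/\ell)\frac{dw}w.$$
Move the contour to $\operatorname{Re}w=-2\lambda$. The pole at $w=0$ gives $L(s)$. By (2) and the polynomial growth of $L$, a possible pole of $L$ and the range $|\operatorname{Im}w|>\mathcal L^2$ contribute $O(T^{-10})$.

For $w=-2\lambda+iy$ with $|y|\le\mathcal L^2$, the bound (2) and the functional equation give
$$|\Psi(w)|\ll T^{-\lambda/\ell}e^{-2\lambda}e^{-c_0|y|^{2/3}},\qquad|L(s+w/\ell)|\ll T^{\lambda/\ell}|L(s+iy/\ell)|.$$
Therefore
$$|L(s)-D(s)|\ll e^{-2\lambda}\int_{|y|\le\mathcal L^2}|L(s+iy/\ell)|\,e^{-c_0|y|^{2/3}}dy+T^{-10}.\tag{9}$$

*Step 3: absorbing the error.* Write $[f]=\big(T^{-1}\int_{T/4}^{4T}|f|^2dt\big)^{1/2}$, and set
$$B(v)=\big[L(s+iv/\ell)M(s)R\big],\qquad B^*=\sup_{|v|\le2\mathcal L^3}e^{-C\sqrt{|v|}}B(v).$$
Trivially $B(v)\ll T^4$ in this range. So $B^*$ is finite, and the values $|v|\ge\mathcal L^3$ contribute $O(1)$ to the supremum.

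For $|v|\le\mathcal L^3$, apply (9) at $s+iv/\ell$ and multiply by $M(s)R(t)$. Minkowski's inequality gives
$$\begin{aligned}\big[(L-D)(s+iv/\ell)M(s)R\big]&\ll e^{-2\lambda}\int_{|y|\le\mathcal L^2}B(v+y)e^{-c_0|y|^{2/3}}dy+T^{-8}\\&\ll e^{-2\lambda}(1+B^*)\,e^{C\sqrt{|v|}}.\end{aligned}\tag{10}$$
Together with (1) and (7), this yields $B^*\ll1+e^{-2\lambda}B^*$. Hence $B^*\ll1$ once $\lambda\ge\lambda_0$, for a large enough constant $\lambda_0$.

Now (10) with $v=0$, combined with (1) and (8), gives $[(L(s)M(s)-1)R]\ll e^{-\lambda/2}$. ∎

## 5. Proof of Theorem 4

We use a variant of Selberg's abscissa $\sigma_{x,t}$ from [14]. For $t\in J$, write each zero as
$$\rho=\frac12+it+\frac{b+iy}\ell .$$
Let $k_0\ge\lambda_0+2$ be a large integer constant. Let $k(t)$ be the least integer $k\ge k_0$ such that
$$\text{every zero with }|b|>k\text{ has }|y|>b^2.\tag{11}$$
Then $k(t)\le\ell/2+1$. Put $J_k=\{t\in J:k(t)=k\}$.

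*Step 1: $k(t)$ is rarely large.* We claim that
$$\int_{J_k}|R(t)|^2dt\ll k^2e^{-k}T\|R\|^2.\tag{12}$$
For $k=k_0$ this follows from (1). Let $k>k_0$ and $t\in J_k$. By minimality and symmetry, there is a zero with $b>k-1$ and $|y|\le b^2$.

The function $E=LM-1$ equals $-1$ at this zero. The sub-mean-value inequality for $|E|^2$, on the disc of radius $1/\ell$ about the zero, gives
$$\pi\le\int_{k-2}^\ell\int_{|v|\le3\lambda^2}\Big|E\Big(\frac12+it+\frac{\lambda+iv}\ell\Big)\Big|^2dv\,d\lambda .$$
Multiply by $|R(t)|^2$ and integrate over $J_k$. Applying Proposition 8 to the translates $R(\cdot-v/\ell)$ proves (12).

*Step 2: counting the zeros near $t$.* Let $t\in J_k$. Put $a=2k$ and $s=\frac12+a/\ell+it$. By (11), $s$ is not a zero. Also by (11), every zero has either $|b|\le a/2$ or $|y|>b^2\ge2|b|$. In both cases
$$b^2\le\tfrac14(a^2+y^2).\tag{13}$$
Hence the reflected pair $\rho$, $1-\bar\rho$ satisfies
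$$\frac{a-b}{(a-b)^2+y^2}+\frac{a+b}{(a+b)^2+y^2}=\frac{2a(a^2+y^2-b^2)}{((a-b)^2+y^2)((a+b)^2+y^2)}\gg\frac k{k^2+y^2}.$$
By (5), it follows that
$$G:=\sum_\rho\frac k{k^2+y^2}\ll\frac1\ell\sum_\rho\operatorname{Re}\frac1{s-\rho}\ll1+\frac1\ell\Big|\frac{L'}L(s)\Big|.$$

Now use (4) with $\xi=\ell$. Put $z=\ell(\rho-s)=b-a+iy$. By (11) we have $\operatorname{Re}z\le\sqrt{|z|}$, and by (13) we have $|z|^2\gg k^2+y^2$. So (2) gives
$$|\Phi(z)/z|\ll|z|^{-2}\ll(k^2+y^2)^{-1}.$$
We obtain
$$G\ll1+|Q_k(t)|+\frac Gk,\qquad\text{where}\quad Q_k(t)=\frac1\ell\sum_n\frac{\Lambda(n)\chi(n)}{n^{1/2+2k/\ell+it}}g\Big(\frac{\log n}\ell\Big).$$
The implied constant does not depend on $k_0$. Choosing $k_0$ large, we absorb the term $G/k$.

Let $n(t)$ be the number of zeros with $|\gamma-t|\le1/\ell$. Then
$$n(t)\le2kG\ll k\big(1+|Q_k(t)|\big).$$
By (6) and Lemma 6 with $\eta=1/\mathcal L$,
$$\|Q_kR\|^2\ll\|R\|^2\,\frac{\mathcal L}{\ell^2}\sum_{n\le e^{2\ell}}\frac{\Lambda(n)}n\ll\|R\|^2.$$
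Thus (1), (12) and Cauchy–Schwarz give, for every resonator $R$,
$$\int_{J_k}n(t)|R(t)|^2dt\ll k^2e^{-k/2}T\|R\|^2\ll e^{-k/3}T\|R\|^2.\tag{14}$$

*Step 3: summing over zeros.* The Sobolev–Gallagher inequality gives
$$|R(\gamma)|^2\ll\ell\int_{|t-\gamma|\le1/\ell}\big(|R(t)|^2+|R'(t)/\ell|^2\big)\,dt.$$
Here $R'/\ell$ is a resonator of norm $\ll\|R\|$. If $|t-\gamma|\le1/\ell$, then $|y|\le1$, so (11) forces $k(t)\ge|b|=\ell|\beta-\frac12|$. By (14), the sum in Theorem 4 is therefore
$$\ll\ell\sum_{k\ge\delta\ell}e^{-k/3}\,T\|R\|^2\ll T^{1-\varepsilon\delta/3}\mathcal L\,\|R\|^2.$$
Since $\varepsilon/3=4\kappa$, the theorem follows. ∎

## 6. Proof of Theorem 5

Put $\xi=\log x$ and integrate (4) horizontally from $\sigma$ to $\infty$. This gives a hybrid formula of the kind in [9]:
$$\log L(\sigma+it)-P_x(\sigma+it,\chi)=\sum_{|\gamma-t|<T/3}\int_{-\infty}^{U}\frac{\Phi(u+iy)}{u+iy}\,du+O(x^{1/2-\sigma}),$$
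where now $U=\xi(\beta-\sigma)$ and $y=\xi(\gamma-t)$. For $u\le U$ we have
$$e^{u+u^+}\le e^{u-U}e^{U+U^+}\le e^{u-U}x^{1/2-\sigma}x^{2|\beta-1/2|}.$$
By (2), each integral is therefore $\ll x^{1/2-\sigma}x^{2|\beta-1/2|}K(y)$, where
$$K(y)=e^{-c_0|y|^{2/3}}\log(2+1/|y|)$$
is integrable on $\mathbb R$.

For $t\in[T,2T+1]$, all the zeros in the sum have $T/2\le\gamma\le3T$. So the integral in Theorem 5 is
$$\ll x^{1/2-\sigma}\Big(T\|R\|^2+\frac1\xi\int_{\mathbb R}K(y)\sum_{T/2\le\gamma\le3T}x^{2|\beta-1/2|}\,|R(\gamma-y/\xi)|^2\,dy\Big).$$
Group the zeros according to $j\le\mathcal L|\beta-\frac12|<j+1$, and apply Theorem 4 to $R(\cdot-y/\xi)$. Since $x\le T^\kappa$, the inner sum is
$$\ll T\mathcal L\|R\|^2\sum_{j\ge0}e^{2\kappa(j+1)-4\kappa j}\ll T\mathcal L\|R\|^2,$$
uniformly in $y$. This proves the theorem. ∎

## 7. Extreme values

We now apply Soundararajan's resonance method [15]. The resonators are adapted from those in [15, 10, 11]. Fix $0<\nu<\theta<\frac12$, take $x=T^\kappa$, and write
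$$\mathbb E_Rf=\int_T^{2T}f(t)|R(t)|^2dt\Big/\int_T^{2T}|R(t)|^2dt.$$
By (1) and Theorem 5, for every nonzero resonator, every $\sigma\ge\frac12$ and every $0\le h\le1$,
$$\mathbb E_R\big|\log L(\sigma+it+ih)-P_x(\sigma+it+ih,\chi)\big|\ll x^{1/2-\sigma}.\tag{15}$$

From now on $r$ is completely multiplicative, with $|r(p)|<1$ and $r(p)=0$ for $p>Y$. We put
$$R_\infty=\sum_{n\ge1}r(n)n^{-it},\qquad R=\sum_{n\le T^\theta}r(n)n^{-it},\qquad \mathcal Z=\|R_\infty\|^2=\prod_p\big(1-|r(p)|^2\big)^{-1}.$$

**Lemma 9.** There are $c_1\in(0,\kappa]$ and $c_2>0$, depending only on $\nu$ and $\theta$, with the following property. Suppose that $2\le Y\le T^{c_1}$, that $|r(p)|\le c_1$ for all $p$, and that $\sum_p|r(p)|^2\log p\le\nu\mathcal L$. Then
$$\sum_{n>T^\theta/Y}|r(n)|^2n^{1/\mathcal L}\ll\Delta\mathcal Z,\qquad\text{where}\quad\Delta=\exp(-c_2\mathcal L/\log Y).$$

*Proof.* We use Rankin's trick with $\alpha=c_1/\log Y\ge1/\mathcal L$. The sum is
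$$\ll T^{-\alpha\theta}\sum_n|r(n)|^2n^\alpha=T^{-\alpha\theta}\mathcal Z\prod_p\Big(1+\frac{|r(p)|^2(p^\alpha-1)}{1-|r(p)|^2p^\alpha}\Big).$$
The product is at most $\exp\big((1+O(c_1))\alpha\nu\mathcal L\big)$. Since $\nu<\theta$, it suffices to take $c_1$ small. ∎

### Proof of Theorem 2

Choose $c^2<\nu<\theta<\frac12$ and $Y=\exp(\log^2\mathcal L)$. Define the $m\times m$ matrix $\Gamma$ by
$$\Gamma_{jk}=\sum_{\mathcal L<p\le Y}\frac{\chi_j(p)\overline{\chi_k(p)}}{p\log p}.$$
By Mertens' theorem in progressions, $\Gamma_{jk}=(\mathbf 1_{j=k}+o(1))/\log\mathcal L$. Let $u=\Gamma^{-1}z$, and define
$$\overline{r(p)}=\frac1{\sqrt p\,\log p}\sum_{k=1}^mu_k\overline{\chi_k(p)}\qquad(\mathcal L<p\le Y),$$
with $r(p)=0$ for other $p$. Then
$$\sum_p\frac{\chi_j(p)\overline{r(p)}}{\sqrt p}=z_j,\qquad\sum_p|r(p)|^2\log p=\sum_j\overline{u_j}z_j=(1+o(1))|z|^2\log\mathcal L.\tag{16}$$
Also $|r(p)|^2\ll|z|^2/\mathcal L=o(1)$. So Lemma 9 applies, and $\|R\|^2\sim\mathcal Z$. From (16) we also get
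$$\sum_p|r(p)|^2\le(1+o(1))|z|^2.\tag{17}$$

Write $P_j=P_x(\frac12+it,\chi_j)$. Replace the numbers $p^{-it}$ by independent uniform variables $X_p$ on the unit circle. Then $\|\cdot\|$ becomes the $L^2$ norm, and $R_\infty=\prod_p(1-r(p)X_p)^{-1}$.

Under the probability density $|R_\infty|^2/\mathcal Z$, the $X_p$ remain independent, and $X_p^k$ has mean $\overline{r(p)}^{\,k}$. Since $Y\le x$, (16) and (17) show that $P_j$ has mean
$$z_j+O\Big(\sum_p|r(p)|^2/p\Big)=z_j+O(1).$$
By independence, its variance is $\ll\sum_{p\le x^2}1/p\ll\log\mathcal L$. Hence
$$\|(P_j-z_j)R_\infty\|^2\ll\mathcal Z\log\mathcal L.$$
By (6), Lemma 9 and Lemma 6 with $\eta=1/\mathcal L$,
$$\|(P_j-z_j)(R_\infty-R)\|^2\ll\mathcal L\Delta\mathcal Z=o(\mathcal Z).$$
The polynomial $(P_j-z_j)R$ has length at most $T$, so (1) gives $\mathbb E_R|P_j-z_j|^2\ll\log\mathcal L$. Combining this with (15),
$$\mathbb E_R\sum_{j=1}^m\big|\log L(\tfrac12+it,\chi_j)-z_j\big|\ll\sqrt{\log\mathcal L}.$$

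Let $\mathcal S$ be the set of $t$ in the theorem. For large $A$, Markov's inequality gives $\int_{\mathcal S}|R|^2dt\gg T\mathcal Z$. Since $R^2$ has length at most $T$, and $d(n)^2\le d_4(n)$,
$$\int_T^{2T}|R|^4dt\ll T\sum_nd(n)^2|r(n)|^2\le T\mathcal Z^4.$$
By Cauchy–Schwarz and (17), $\mathcal S$ has measure $\gg T\mathcal Z^{-2}\ge Te^{-3|z|^2}$. This proves Theorem 2, and hence Theorem 1. ∎

### Proof of Theorem 3

We first make a general computation. Let $F=\sum f(n)n^{-it}$ be supported on prime powers $n\le x^2$, with $f(n)\ll n^{-1/2}$. Let $\mathcal P$ be a set of primes up to $Y\le T^{c_1}$, with $\sum_{p\in\mathcal P}1/p\ll1$. Put
$$W=\sum_{p\in\mathcal P}\frac{|f(p)|^2}{\log p},\qquad r(p)=\sqrt{\frac{\nu\mathcal L}W}\,\frac{f(p)}{\log p}\,\mathbf 1_{p\in\mathcal P}.$$
Suppose that $\max_p|r(p)|=o(1)$. Then Lemma 9 applies. Polarizing (1), and using $\|FR\|\ll x\|R\|$ and $x^3T^\theta=o(T)$, we get
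$$\mathbb E_RF=\sum_nf(n)\overline{r(n)}\,\omega_n+o(1),\qquad\omega_n=\frac1{\|R\|^2}\sum_{b\le T^\theta/n}|r(b)|^2\in[0,1].$$
By Lemma 9, $\omega_p=1+O(\Delta)$ for $p\in\mathcal P$. Higher prime powers contribute $O(\sum_p|r(p)|^2/p)=o(1)$. Therefore
$$\mathbb E_RF=(1+O(\Delta))\sqrt{\nu W\mathcal L}+o(1).\tag{18}$$

**(a)** Take
$$F=\mp i\big(P_x(\tfrac12+it+ih,1)-P_x(\tfrac12+it,1)\big).$$
By (15), $\pm\pi\,\mathbb E_R\big(S(t+h)-S(t)\big)=\operatorname{Re}\mathbb E_RF+O(1)$, with a constant depending only on $\theta$.

Let $B$ be a large constant, and let $\mathcal P=\{p:1/B<h\log p\le B\}$ and $Y=e^{B/h}$. If $A\ge B/c_1$, then $Y\le T^{B/A}\le T^{c_1}$, and every $p\in\mathcal P$ exceeds $\mathcal L$. For $p\in\mathcal P$ we have $|f(p)|=2|\sin(\frac h2\log p)|/\sqrt p$. By Mertens' theorem,
$$W\sim h\int_{1/B}^B\frac{4\sin^2(u/2)}{u^2}\,du .$$
The integral tends to $\pi$ as $B\to\infty$. Moreover $|r(p)|^2\ll h\mathcal L/p\le h=o(1)$ on $\mathcal P$, and $\Delta\le e^{-c_2A/B}$.

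Choose $\nu$ close to $\frac12$, then $B$ large, then $A$ large. By (18), the ratio of $\operatorname{Re}\mathbb E_RF$ to $\sqrt{\pi h\mathcal L/2}$ is then as close to $1$ as we wish. The error $O(1)$ is absorbed because $h\mathcal L\ge A$. Dividing by $\pi$ proves (a).

**(b)** Let $0<c<c'<1$, let $k$ be large, and take $h=2\pi(k\pm c\sqrt k)/\mathcal L$. By the Riemann–von Mangoldt formula, for $t\in[T,2T]$ the number of ordinates in $(t,t+h]$ is
$$k\pm c\sqrt k+S(t+h)-S(t)+o(1).$$
By (a), we can choose $t$ with $\mp(S(t+h)-S(t))\ge c'\sqrt k$.

With the upper sign, the interval contains at most $k-1$ ordinates. So $\gamma_{n+k}-\gamma_n>h$, where $\gamma_n$ is the last ordinate not exceeding $t$. With the lower sign, the interval contains at least $k+1$ ordinates, so $\gamma_{n+k}-\gamma_n<h$ for some $\gamma_n$ in it. In both cases $\log\gamma_n\sim\mathcal L$. Letting $T\to\infty$ proves (b).

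**(c)** Littlewood's formula [17, Theorem 9.9] states that
$$\pi S_1(t)=\int_{1/2}^\infty\log|\zeta(\sigma+it)|\,d\sigma+O(1).$$
Take $F=\pm\int_{1/2}^\infty P_x(\sigma+it,1)\,d\sigma$. Integrating (15) over $\sigma$ gives $\pm\pi\,\mathbb E_RS_1=\operatorname{Re}\mathbb E_RF+O(1)$.

Let $\mathcal P$ be the set of primes in $(\mathcal L,\mathcal L^2]$, and $Y=\mathcal L^2$. On $\mathcal P$ we have $|f(p)|=1/(\sqrt p\log p)$. Hence $W\asymp(\log\mathcal L)^{-3}$ and $|r(p)|^2\ll1/\log\mathcal L$. Now (18) proves (c). ∎
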